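\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stability criterion and linear instability of ground state travelling waves for the three-dimensional Gross--Pitaevskii equation without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the travelling waves of least action for the Gross--Pitaevskii equation in $\R^3$. Jones, Putterman and Roberts conjectured that a wave is stable if the momentum decreases with the speed, and unstable if it increases. This criterion was known under a nondegeneracy hypothesis, which we remove. For all subsonic speeds outside a discrete set, the momentum is an analytic function of the speed, the set of ground states is orbitally stable where its derivative is negative, and each ground state is orbitally unstable where it is positive. We also prove that every ground state with speed $c$ close to the speed of sound has exactly one unstable eigenvalue, of order $(2-c^2)^{3/2}$. From this we deduce that the momentum is strictly increasing there.
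\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The subject of this paper is the stability of travelling waves for the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0\quad\mbox{in }\R^3\times\R .
\end{equation}
A travelling wave is a solution $\Psi(x,t)=U(x_1-ct,x_\perp)$, where $x_\perp=(x_2,x_3)$. Its profile satisfies
\begin{equation}\label{TW}
F_c(U):=-\Delta U+ic\,\partial_1U-(1-|U|^2)U=0 .
\end{equation}
The speed of sound is $\sqrt2$, and we always take $0<c<\sqrt2$.

We first specify the waves under study. The energy space is
\[
\cE:=\{\psi:\ \psi-1\in\dot H^1(\R^3),\ 1-|\psi|^2\in L^2(\R^3)\},
\]
where $\dot H^1\subset L^6$, with the distance $\|\nabla(\psi-\tilde\psi)\|_{L^2}+\||\psi|^2-|\tilde\psi|^2\|_{L^2}$. Write $\ip fg:=\Re\int f\bar g$. The energy, the momentum and the action are
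\[
E(\psi):=\int\frac{|\nabla\psi|^2}2+\frac{(1-|\psi|^2)^2}4,\quad
P(\psi):=-\frac12\ip{i\partial_1\psi}{\psi-1},\quad S_c:=E-cP ,
\]
where $P$ is extended by continuity from $1+C_c^\infty$ to $\cE$. The Cauchy problem is globally well-posed in $\cE$, and $E$ and $P$ are conserved (see \cite{CM2,Ge1,Ge2}). A \emph{ground state} is a nonconstant solution of \eqref{TW} in $\cE$ whose action is minimal among such solutions. We denote the set of ground states by $\cG_c$ and their action by $T(c)$. Their existence is due to Mari\c s \cite{Ma}:

\begin{proposition}\label{prop:ex}
For every $c\in(0,\sqrt2)$, the set $\cG_c$ is not empty. After a translation, each of its elements is symmetric about the $x_1$-axis.
\end{proposition}

In the computations of Jones and Roberts \cite{JR}, the points $(P(U),E(U))$ form two arcs that meet at a cusp. The momentum decreases with $c$ on the ``lower branch'' and increases on the ``upper branch''. Jones, Putterman and Roberts \cite{JPR} conjectured that the lower branch is stable and the upper branch is unstable; see also \cite{BR} and the introductions of \cite{CM2,Ma}. The earlier results are as follows.

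\begin{remark}
{\rm (i)} The minimizers of $E$ at fixed $P$ (see \cite{BGS,CM2}) form an orbitally stable set, by Chiron and Mari\c s \cite{CM2}. This concerns only the part of the lower branch below the line $E=\sqrt2P$.
\\
{\rm (ii)} The closest work is that of Lin, Wang and Zeng \cite{LWZ} (see also \cite{JLZ}). They proved the conjectured criterion, linearly and nonlinearly, \emph{assuming} that the kernel of the linearized operator comes only from translations. To our knowledge, this nondegeneracy has not been established in the literature. Nor was it clear that the ground states form a continuum (see \cite{Ma}), so that even the meaning of $dP/dc$ was in question.
\\
{\rm (iii)} As $c\to\sqrt2$, rescaled ground states converge to ground states of the KP-I equation \cite{CM1}. The latter are nonlinearly unstable for the KP-I flow \cite{Liu}, but they are not known to be nondegenerate either.
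\\
{\rm (iv)} For recent progress on the existence problem in the plane, see \cite{GLQW}.
\end{remark}

Our statements use the following terms.
\\
\textbullet~For $U\in\cG_c$, we put
\[
L_Uy:=-\Delta y+ic\,\partial_1y-(1-|U|^2)y+2\Re(\bar Uy)U .
\]
In the moving frame, the linearization of \eqref{GP} is $\partial_ty=-iL_Uy$.
\\
\textbullet~An \emph{unstable eigenvalue} is an eigenvalue with positive real part of the complexification of the real-linear operator $-iL_U:H^2\to L^2$.
\\
\textbullet~A set $\mathcal O\subset\cE$ is \emph{orbitally stable} if for each $\eta>0$ there is $\delta>0$ such that ${\rm dist}(\Psi(0),\mathcal O)<\delta$ implies ${\rm dist}(\Psi(t),\mathcal O)<\eta$ for all $t\ge0$. A wave is \emph{orbitally unstable} if the set of its translates is not orbitally stable.

The first result gives a meaning to the two branches.

\begin{theorem}\label{thm:curve}
There is a set $\Sigma\subset(0,\sqrt2)$, with no accumulation point in $(0,\sqrt2)$, such that the following holds for $c\notin\Sigma$. Every $U\in\cG_c$ lies on a real-analytic curve $c'\mapsto U_{c'}\in\cG_{c'}$ defined near $c$. All elements of $\cG_c$ have the same momentum $p(c)$. The function $p$ is real-analytic, and $T'=-p$. On each component of $(0,\sqrt2)\setminus\Sigma$, the derivative $p'$ is positive, negative, or identically zero.
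\end{theorem}

Analyticity of the curve refers to the coordinates \eqref{chart} below. The proof is in Section \ref{sec:curve}. Our main result is the conjectured criterion, in the whole subsonic range and with no spectral hypothesis.

\begin{theorem}\label{thm:crit}
Let $c\in(0,\sqrt2)\setminus\Sigma$.
\\
{\rm (i)} If $p'(c)<0$, then $\cG_c$ is orbitally stable.
\\
{\rm (ii)} If $p'(c)>0$, then every $U\in\cG_c$ is orbitally unstable.
\\
{\rm (iii)} If $p'(c)\le0$, then no $U\in\cG_c$ has an unstable eigenvalue.
\end{theorem}

We prove it in Section \ref{sec:crit}. Once Theorem \ref{thm:curve} is available, we can adapt the variational arguments of Shatah \cite{Sh} for (i), and of Grillakis, Shatah and Strauss \cite{GSS} and Gon\c calves Ribeiro \cite{GR} for (ii).

For a degenerate wave, orbital instability does not by itself give an unstable eigenvalue, as the Hamiltonian $y^4-x^2$ in the plane shows. The next theorem provides the eigenvalue near the speed of sound, where Berloff and Roberts \cite{BR} studied it formally.

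\begin{theorem}\label{thm:lin}
There are $c_*<\sqrt2$ and $C>0$ such that, for $c_*<c<\sqrt2$, every $U\in\cG_c$ has exactly one unstable eigenvalue $\lambda$. It is real, its eigenspace is one-dimensional, and
\[
C^{-1}(2-c^2)^{3/2}\le\lambda\le C(2-c^2)^{3/2}.
\]
\end{theorem}

The last theorem locates parts of both branches.

\begin{theorem}\label{thm:slope}
{\rm (i)} We have $p'>0$ on $(c_*,\sqrt2)\setminus\Sigma$. Moreover, if $c_*<c_1<c_2<\sqrt2$ and $U_j\in\cG_{c_j}$, then $P(U_1)<P(U_2)$ and $E(U_1)<E(U_2)$.
\\
{\rm (ii)} There is an open interval of speeds on which $p'<0$ and the ground states satisfy $E>\sqrt2P$. For these speeds $\cG_c$ is orbitally stable, although its elements do not minimize the energy at fixed momentum.
\end{theorem}

We take our approach from Akahori, Ibrahim and Kikuchi \cite{AIK}, who studied standing waves of a Schr\"odinger equation with a Sobolev critical term. They do not compute the derivative of the mass. They first obtain an unstable eigenvalue from a negative direction of the limiting problem, and then read off the sign of the derivative from the instability and the Morse index. Their eigenvalue comes from a minimization problem which requires the kernel of the nonnegative half $L_-$ of the linearization, but not that of the other half $L_+$. This is what makes the method suitable here.

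A travelling wave is not real-valued, so there is no evident operator $L_-$. We find one in the KP-I limit. The Fourier transform of a KP-I ground state is positive, and odd perturbations change only its phase. The Hessian on odd functions is then the integral of a square, and its kernel can be computed (Lemma \ref{lem:odd}). Positivity on the Fourier side was used in stability theory by Albert \cite{Al}, and the Fourier rearrangement that we employ appears in \cite{BLSS}. Theorems \ref{thm:lin} and \ref{thm:slope} are proved in Sections \ref{sec:lin} and \ref{sec:slope}.

\begin{remark}
We do not prove that $\Sigma$ consists of a single cusp, and we do not exclude intervals below $c_*$ on which $p$ is constant. Uniqueness of ground states is unknown, so stability concerns the set $\cG_c$, as in \cite{CM2}, whereas instability concerns each wave. For $c\le c_*$ and $p'(c)>0$, we prove orbital instability but not the existence of an unstable eigenvalue.
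\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic properties of ground states}

We split the action as $S_c=A+B_c$, where $B_c:=K+V-cP$ and
\[
A(\psi):=\tfrac12\|\nabla_\perp\psi\|_{L^2}^2,\quad
K(\psi):=\tfrac12\|\partial_1\psi\|_{L^2}^2,\quad
V(\psi):=\tfrac14\|1-|\psi|^2\|_{L^2}^2 .
\]
The dilation $\psi^\sigma(x):=\psi(x_1,x_\perp/\sigma)$ preserves $A$ and multiplies $K$, $V$ and $P$ by $\sigma^2$. The following facts are taken from \cite{Ma}; see Section 6 there for (iii), and also \cite{CM1} for (i).

\begin{lemma}\label{lem:Ma}
{\rm (i)} Every solution of \eqref{TW} in $\cE$ satisfies $B_c=0$ and $K=A+V$.
\\
{\rm (ii)} $T(c)=\min\{A(\psi):\psi\in\cE\setminus\{1\},\ B_c(\psi)=0\}>0$.
\\
{\rm (iii)} Suppose that $B_c(\psi_n)\to0$, that $\limsup A(\psi_n)\le T(c)$, and that $(K+V)(\psi_n)$ stays between two positive constants. Then, after translations, a subsequence converges in $\cE$ to $U^\sigma$ for some $U\in\cG_c$ and $\sigma>0$.
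\\
{\rm (iv)} $P$ is bounded on every set on which $E$ is bounded.
\end{lemma}

We draw some consequences for the function $T$.

\begin{lemma}\label{lem:T}
{\rm (i)} If $A(\psi)\le T(c)$, then $B_c(\psi)\ge0$.
\\
{\rm (ii)} For $U\in\cG_c$ and $c'\to c$,
\begin{equation}\label{support}
T(c')\le T(c)-(c'-c)P(U)+O((c'-c)^2).
\end{equation}
{\rm (iii)} If $U_n\in\cG_{c_n}$ and $c_n\to c\in(0,\sqrt2)$, then after translations a subsequence converges to an element of $\cG_c$.
\\
{\rm (iv)} $T$ is continuous and strictly decreasing, and $T(c)\to\infty$ as $c\to0$.
\end{lemma}

\begin{proof}
For $\psi_l:=\psi(x_1/l,x_\perp)$ we have
\[
A(\psi_l)=lA(\psi),\qquad B_c(\psi_l)=l^{-1}K(\psi)+lV(\psi)-cP(\psi).
\]
If $B_c(\psi)<0$, then $K(\psi)>0$, so $B_c(\psi_l)=0$ for some $l<1$. Thus $T(c)<A(\psi)$, which proves (i). For $\psi=U$ we have $V-K=-T(c)\ne0$. Hence $B_{c'}(U_l)=0$ has a smooth solution $l(c')$ with $l(c)=1$ and $l'(c)=-P(U)/T(c)$. The inequality $T(c')\le l(c')T(c)$ gives (ii).

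For (iii), choose $\sigma_n$ so that $\psi_n:=U_n^{\sigma_n}$ satisfies $K+V=1$. Then $P(\psi_n)=1/c_n$ and $B_c(\psi_n)\to0$, while $\limsup A(\psi_n)\le T(c)$ by (ii). By Lemma \ref{lem:Ma} we may assume $\psi_n\to U^\sigma$. Since $\sigma_n^2=(K-V)(\psi_n)/A(\psi_n)\to\sigma^2$, we get $U_n\to U$.

Continuity of $T$ follows from (iii). If $U\in\cG_c$ and $c'>c$, then $P(U)>0$ and $B_{c'}(U)<0$, so $T(c')<T(c)$ by (i). Finally, if $c_n\to0$, the normalized functions above satisfy $P(\psi_n)\to\infty$ and $E(\psi_n)=T(c_n)+1$. So $T(c_n)\to\infty$ by Lemma \ref{lem:Ma}(iv).
\end{proof}

Next we put coordinates on $\cE$. Let $X$ be the real Hilbert space of functions $u=u_1+iu_2$ with $u_1\in H^1$ and $u_2\in\dot H^1$. Fix a real even $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $0$. By G\'erard \cite{Ge2}, the map
\begin{equation}\label{chart}
\Gamma(u):=1+u-\tfrac12\chi(D)u_2^2
\end{equation}
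is a homeomorphism of $X$ onto $\cE$. It was used for the stability problem in \cite{LWZ}.

\begin{lemma}\label{lem:chart}
The functionals $A$, $K$, $V$ and $P$, composed with $\Gamma$, are continuous polynomials on $X$. The critical points of $S_c\circ\Gamma$ correspond to the solutions of \eqref{TW}. At every point, the Hessian of $S_c\circ\Gamma$ is the sum of a coercive form and a compact form.
\end{lemma}

\begin{proof}
For $f,g\in\dot H^1$ we have $\|fg\|_{L^3}+\|\nabla(fg)\|_{L^{3/2}}\le C\|\nabla f\|_{L^2}\|\nabla g\|_{L^2}$. So the bilinear maps $\nabla\chi(D)(fg)$ and $(1-\chi(D))(fg)$ are bounded into $L^2$, and $\chi(D)(fg)$ is bounded into $L^4$. Put $q(u):=u_1+\frac12(1-\chi(D))u_2^2$. Then
\[
|\Gamma(u)|^2-1=2q(u)+\big(u_1-\tfrac12\chi(D)u_2^2\big)^2,\qquad
P(\Gamma(u))=\ip{q(u)}{\partial_1u_2}.
\]
Thus each functional is an $L^2$ product of polynomial maps $X\to L^2$ vanishing at $0$. The derivative $\Gamma'(u)v=v-\chi(D)(u_2v_2)$ maps the dense set $C_c^\infty$ into $H^1$, and its range contains $C_c^\infty$. This identifies the critical points.

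The Hessian at $0$ is $\int|\nabla v|^2+2v_1^2-2cv_1\partial_1v_2$, which is coercive because $c<\sqrt2$. Let $N$ be the nonlinear part of one of the maps $X\to L^2$ above, and let $v_n\rightharpoonup0$ in $X$. By Rellich's theorem, $N'(u)v_n\to0$ in $L^2$ for $u\in C_c^\infty$, and then for every $u$ by density. Also $N''(u)(v_n,v_n)$ is bounded in $L^2$ and tends to $0$ as a distribution, hence weakly. So the difference of the Hessians at $u$ and at $0$ tends to $0$ along $v_n$, and is therefore compact.
\end{proof}

Let $U=\Gamma(u)\in\cG_c$. By Gravejat \cite{Gr}, $U$ is smooth, $\nabla U\in H^k$ for all $k$, $U-1=O(|x|^{-2})$ and $1-|U|^2=O(|x|^{-3})$. Hence $\Gamma'(u)$ is an automorphism of $X$, and
\[
\ip{L_Uy}{y},\qquad P'(U)y=-\ip{i\partial_1U}{y},\qquad A'(U)y=\ip{\nabla_\perp U}{\nabla_\perp y}
\]
extend continuously from $H^1$ to $X$. With $y=\Gamma'(u)v$, they are the Hessian of $S_c\circ\Gamma$ and the derivatives of $P\circ\Gamma$ and $A\circ\Gamma$ in the direction $v$. This is clear for $v\in C_c^\infty$, and follows in general by density. Neither $P'(U)$ nor $A'(U)$ is zero. The next lemma says that the Morse index is one (cf.\ \cite{LWZ}).

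\begin{lemma}\label{lem:index}
Let $U\in\cG_c$ and $y\in X$.
\\
{\rm (i)} If $A'(U)y=0$, then $\ip{L_Uy}y\ge0$.
\\
{\rm (ii)} There is $e\in X$ with $\ip{L_Ue}e<0$.
\\
{\rm (iii)} For any such $e$, if $\ip{L_Ue}y=0$ and $\ip{L_Uy}y\le0$, then $L_Uy=0$.
\end{lemma}

\begin{proof}
Since $B_c'(U)=-A'(U)\neq0$, the set $\{B_c=0\}$ is a smooth hypersurface near $U$. The critical point $U$ minimizes $S_c$ on it, which gives (i).

For (ii), take $U$ axially symmetric. Then $e_0:=1_{\{x_2>0\}}\partial_2U$ is in $H^1$, and $\ip{L_Ue_0}{e_0}=0$ because $L_U\partial_2U=0$. If the form were nonnegative, we would have $L_Ue_0=0$. Unique continuation would give $e_0=0$, and so $U=1$.

By (i), the form is negative definite on no plane. It is therefore nonnegative on the hyperplane $\ip{L_Ue}{\cdot}=0$. In the situation of (iii), the Cauchy--Schwarz inequality shows that $L_Uy$ vanishes on this hyperplane. It also vanishes on $e$.
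\end{proof}

Finally, we describe the limit $c\to\sqrt2$. Put
\[
m(\xi):=1+\xi_1^2+2|\xi_\perp|^2/\xi_1^2\ \ge\ \max\{1,2|\xi|\},
\]
and let $Y$ be the space of real functions with $\|f\|_Y^2:=\int m|\hat f|^2<\infty$. The Fourier transform is unitary. By de Bouard and Saut \cite{dBS}, $Y\subset L^3$ and the quotient $\int f^3/\|f\|_Y^3$ attains its maximum. A \emph{KP-I ground state} is a nonzero solution in $Y$ of
\begin{equation}\label{KP}
m(D)W=W^2
\end{equation}
with least action $\frac12\|W\|_Y^2-\frac13\int W^3$. Since solutions satisfy $\|W\|_Y^2=\int W^3$, these are exactly the solutions that maximize the quotient. In this normalization, Theorem 6 of \cite{CM1} gives the following.

\begin{lemma}\label{lem:CM}
Let $c_n\to\sqrt2$, $U_n\in\cG_{c_n}$ and $\e_n:=(2-c_n^2)^{1/2}$. Then $T(c_n)/\e_n$ has a positive limit. For large $n$ we have $|U_n|\ge\frac12$ and
\[
U_n(x)=(1+\e_n^2a_n(z))e^{i\e_n\theta_n(z)},\qquad z=(\e_nx_1,\e_n^2x_\perp).
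\]
Along a subsequence and after translations, $a_n\to-W/6$ and $\partial_1\theta_n\to-\sqrt2\,W/6$ in $W^{1,q}(\R^3)$ for all $1<q<\infty$, where $W$ is a KP-I ground state.
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:curve}}\label{sec:curve}

As in analytic bifurcation theory \cite{BT}, we replace nondegeneracy by the structure of real-analytic sets. We use the following properties of globally subanalytic sets, called \emph{definable} below (see \cite{DM}). The class contains the graphs of analytic functions restricted to compact boxes, and it is closed under first-order definitions. A definable subset of $\R$ is a finite union of points and intervals. A definable subset of $\R\times\R^k$ is a finite union of analytic cells. A bounded analytic cell is built from a point or an open interval of the first axis by adding one coordinate at a time. At each step one takes either the graph of an analytic function $f$, or the band between two analytic functions $f<g$.

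In particular, every point of a bounded cell over an interval lies on an analytic section of the cell over that interval. Indeed, at each step one follows $f$, or $(1-t)f+tg$ with a suitable constant $t\in(0,1)$.

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Fix $c_0$ and $\Gamma(u_0)\in\cG_{c_0}$. By Lemma \ref{lem:chart}, the analytic Lyapunov--Schmidt reduction applies at $(c_0,u_0)$. It gives a compact interval $I$ centered at $c_0$, a compact box $Q\subset\R^k$, a neighborhood $\mathcal U$ of $u_0$, and an analytic map $u(c,s)\neq0$ defined near $I\times Q$, with the following properties. For $c\in I$, every critical point of $S_c\circ\Gamma$ in $\mathcal U$ has the form $u(c,s)$ with $s\in Q$. Moreover, $u(c,s)$ is critical if and only if $\nabla_sf(c,s)=0$, where $f(c,s):=S_c(\Gamma(u(c,s)))$.

By Lemma \ref{lem:T}(iii), we can choose finitely many such reductions, indexed by $j$, and a common interval $I$, so that every ground state with speed in $I$ has a translate in some $\Gamma(\mathcal U_j)$. All nonconstant solutions have action at least $T(c)$. Hence
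\[
T(c)=\min\{f_j(c,s):\ j\mbox{ arbitrary},\ s\in Q_j,\ \nabla_sf_j(c,s)=0\}\qquad(c\in I).
\]
So $T|_I$ is definable, and so are the sets
\[
Z_j:=\{(c,s)\in I\times Q_j:\ \nabla_sf_j(c,s)=0,\ f_j(c,s)=T(c)\}.
\]
Decompose them into analytic cells, and discard the finitely many speeds which are the projection of a cell. For any other $c\in I$, each $U\in\cG_c$ is represented, up to translation, by a point of a cell over an open interval. An analytic section through this point gives the curve $U_{c'}$.

Thus the speeds at which some ground state lies on no such curve form a locally finite set $\Sigma_0$. For $c\notin\Sigma_0$, the function $T(c')=S_{c'}(U_{c'})$ is analytic near $c$. Since $S_c'(U)=0$, we get $T'(c)=-P(U)$ for every $U\in\cG_c$. The zero set of $T''$ is locally definable, so its isolated points form a locally finite subset of $(0,\sqrt2)$. We add them to $\Sigma_0$ to obtain $\Sigma$.
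\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:crit}}\label{sec:crit}

The slope and the dynamics are linked through the following condition on $U\in\cG_c$:
\begin{equation}\label{N}
P'(U)y=0\quad\mbox{and}\quad\ip{L_Uy}y<0\qquad\mbox{for some }y\in X .
\end{equation}
The next lemma is our version of the argument in Section 5 of \cite{AIK}. It does not involve the kernel of $L_U$.

\begin{lemma}\label{lem:N}
Let $U\in\cG_c$.
\\
{\rm (i)} If $c\notin\Sigma$, then \eqref{N} holds if and only if $p'(c)>0$.
\\
{\rm (ii)} If $U$ has an unstable eigenvalue, then \eqref{N} holds. Moreover, this eigenvalue is unique and real, and its eigenspace is one-dimensional.
\end{lemma}

\begin{proof}
(i) Differentiating the equation along the curve of Theorem \ref{thm:curve}, we obtain $v\in X$ with
\[
L_Uv=P'(U)\ne0,\qquad\ip{L_Uv}v=p'(c).
\]
If $y$ satisfies \eqref{N}, then $\ip{L_Uy}v=0$, and Lemma \ref{lem:index}(iii) forces $p'(c)>0$. Conversely, let $p'(c)>0$ and take $e$ from Lemma \ref{lem:index}(ii). Then $y:=e-\ip{L_Uv}ev/p'(c)$ satisfies $P'(U)y=0$ and $\ip{L_Uy}y\le\ip{L_Ue}e<0$.

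(ii) Let $\mathcal N\subset H^2$ be the real space whose complexification is spanned by the eigenvectors of all unstable eigenvalues. It is invariant under $-iL_U$, and $L_U$ is injective on it. Its elements generate solutions of the linearized equation that tend to $0$ as $t\to-\infty$. For two such solutions, $\ip{L_Uy}{\tilde y}$ is conserved. So is $P'(U)y$, because $L_U\partial_1U=0$. Both quantities therefore vanish on $\mathcal N$. By Lemma \ref{lem:index}(iii), the functional $\ip{L_Ue}\cdot$ is injective on $\mathcal N$. Hence $\dim\mathcal N=1$.

Let $y$ span $\mathcal N$, so that $-iL_Uy=\lambda y$ with $\lambda>0$. If \eqref{N} failed, the Cauchy--Schwarz inequality on $\ker P'(U)$ would make $L_Uy$ a real multiple of $i\partial_1U$. Then $y$ would be a real multiple of $\partial_1U$, and $L_Uy=0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
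Part (iii) is contained in Lemma \ref{lem:N}.

We prove (i). Let $\Psi_n$ be solutions with ${\rm dist}(\Psi_n(0),\cG_c)\to0$, and let $t_n\ge0$. It suffices to show that ${\rm dist}(\Psi_n(t_n),\cG_c)\to0$ along a subsequence. By Lemma \ref{lem:T}(iii), we may assume $\Psi_n(0)\to U\in\cG_c$. Since $T''(c)>0$, for every small $\delta>0$ we have
\[
\lim_{n\to\infty}S_{c\pm\delta}(\Psi_n(0))=T(c)\pm\delta T'(c)<T(c\pm\delta).
\]
By Lemma \ref{lem:T}(i), the equality $A(\psi)=T(c\pm\delta)$ implies $S_{c\pm\delta}(\psi)\ge T(c\pm\delta)$. The actions are conserved, so for large $n$ the continuous function $A(\Psi_n(t))$ never takes these two values. Hence
\[
T(c+\delta)<A(\Psi_n(t))<T(c-\delta)\qquad\mbox{for all }t .
\]
As $\delta$ is arbitrary, $\psi_n:=\Psi_n(t_n)$ satisfies $A(\psi_n)\to T(c)$. Consequently $B_c(\psi_n)\to0$ and $(K+V)(\psi_n)\to cp(c)>0$. By Lemma \ref{lem:Ma}(iii), a subsequence converges after translations to $\tilde U^\sigma$ with $\tilde U\in\cG_c$. Conservation of momentum gives $\sigma^2p(c)=p(c)$, so $\sigma=1$.

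We turn to (ii). Take $U$ axially symmetric. By Lemma \ref{lem:N}, there is $y$ as in \eqref{N}. Split $y$ into its even and odd parts under $x_\perp\mapsto-x_\perp$. These are $L_U$-orthogonal, and $P'(U)$ and $A'(U)$ vanish on the odd part. By Lemma \ref{lem:index}(i), the even part also satisfies \eqref{N}. By density, we may thus assume
\begin{equation}\label{ychoice}
y\in C_c^\infty,\qquad\ip{L_Uy}y<0,\qquad\ip{\partial_kU}{iy}=0\quad(k=1,2,3).
\end{equation}
Note that $B_c'(U)y=-A'(U)y\ne0$, again by Lemma \ref{lem:index}(i).

For small $s\neq0$, the datum $\psi_0:=U+sy$ satisfies $S_c(\psi_0)<T(c)$. Let $\psi(t)$ be the solution in the moving frame, so that $\partial_t\psi=-iF_c(\psi)$. Suppose that it stays within distance $\eta$ of the translates of $U$ for all $t\ge0$. We derive a contradiction for a small $\eta$ independent of $s$.

Choose $\zeta_j\in C_c^\infty$ with $\ip{\partial_kU}{\zeta_j}=\delta_{jk}$. The functions $(t,b)\mapsto\ip{\psi(\cdot+b,t)}{\zeta_j}$ are $C^1$. By the implicit function theorem, there is a $C^1$ path $b(t)\in\R^3$ such that $\phi(t):=\psi(\cdot+b(t),t)$ satisfies $\ip{\phi-U}{\zeta_j}=0$, and ${\rm dist}(\phi(t),U)$ is uniformly small with $\eta$. Define $\tilde y(t):=y+\sum_j\gamma_j(t)\,i\zeta_j$ by the conditions $\ip{\partial_k\phi}{i\tilde y}=0$, $k=1,2,3$. The matrix of this linear system is close to minus the identity, so the real numbers $\gamma_j$ are small by \eqref{ychoice}.

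The function $\Lambda(t):=\ip{\phi-U}{iy}$ is bounded and $C^1$. Since $\ip{\partial_t\phi}{\zeta_j}=0$ and $\partial_t\phi=-iF_c(\phi)+\dot b\cdot\nabla\phi$, we have
\[
\Lambda'(t)=\ip{\partial_t\phi}{i\tilde y}=-\ip{F_c(\phi)}{\tilde y}=-h'(0),
\qquad h(\tau):=S_c(\phi+\tau\tilde y).
\]
Both $h(\tau)$ and $B_c(\phi+\tau\tilde y)$ are polynomials in $\tau$, with coefficients continuous in $(\phi,\gamma)$. At $(\phi,\gamma)=(U,0)$, the first satisfies $h''(0)<0$ and the second has a simple zero at $0$. Fix a small $\tau_0>0$, and then a small $\eta$. For every $t$, the function $h$ is then concave on $[-\tau_0,\tau_0]$, and this interval contains a point $\tau$ with $B_c(\phi+\tau\tilde y)=0$ and $\phi+\tau\tilde y\neq1$. Therefore
\[
T(c)\le h(\tau)\le h(0)+\tau h'(0)\le S_c(\psi_0)+\tau_0|\Lambda'(t)| .
\]
So $|\Lambda'|$ has a positive lower bound, which contradicts the boundedness of $\Lambda$.
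\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:lin}}\label{sec:lin}

We first produce an eigenvalue for the limiting problem, and then transfer it to \eqref{GP}.

\noindent{\bf Notation.} In this section, $W$ is a KP-I ground state given by Lemma \ref{lem:CM}. In particular, $W\in H^1\cap W^{1,6}$, so $W$ is bounded and tends to $0$ at infinity. We put $\kappa:=(2\pi)^{-3/2}$ and $H:=m(D)-2W:Y\to Y^*$. The words even and odd refer to $z\mapsto-z$.

Since $Y\subset H^{1/2}$, the form $\int Wf^2$ is weakly sequentially continuous on $Y$. Hence $H$ is a Fredholm operator. The following lemma shows that its odd part can play the role of $L_-$.

\begin{lemma}\label{lem:odd}
After a translation, $\hat W>0$ almost everywhere, and so $W$ is even. The operator $H$ is nonnegative on odd functions, and its odd kernel is $Z:={\rm span}\{\partial_1W,\partial_2W,\partial_3W\}$.
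\end{lemma}

\begin{proof}
For $f,g,h\in Y$,
\begin{equation}\label{tri}
\int fgh=\kappa\iint\hat f(\xi)\hat g(\eta)\hat h(-\xi-\eta)\,d\xi\,d\eta .
\end{equation}
The integral converges absolutely. To see this, replace each Fourier transform by its modulus restricted to a ball, and use $Y\subset L^3$.

Define $W^\sharp\in Y$ by $\widehat{W^\sharp}=|\hat W|$. It has the same norm as $W$, and $\int(W^\sharp)^3\ge\int W^3$. Since $W$ is a maximizer, equality holds. Thus $W^\sharp$ also solves \eqref{KP}, and
\begin{equation}\label{phase}
\hat W(\xi)\hat W(\eta)\hat W(-\xi-\eta)\ge0\quad\mbox{a.e.}
\end{equation}
The function $G:=m\hat W=\widehat{W^2}$ is continuous, $G(0)>0$, and $|G|=\kappa|\hat W|*|\hat W|$. If $G$ has no zero in an open ball centered at $0$, this identity shows that it has none in the ball of twice the radius. So $G$ never vanishes. By \eqref{phase}, $G/|G|$ is a continuous character of $\R^3$. A translation makes it equal to $1$.

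An odd $f\in Y$ can now be written as $\hat f=i\vartheta\hat W$, with $\vartheta$ real and odd. On the set $\{\xi+\eta+\zeta=0\}$, consider the positive measure $d\omega:=\kappa\hat W(\xi)\hat W(\eta)\hat W(\zeta)\,d\xi\,d\eta$. It is invariant under permutations of $(\xi,\eta,\zeta)$. From \eqref{KP} and \eqref{tri},
\[
\|f\|_Y^2=\int\vartheta(\xi)^2\,d\omega,\qquad\int Wf^2=-\int\vartheta(\xi)\vartheta(\eta)\,d\omega .
\]
Hence
\begin{equation}\label{square}
\ip{Hf}f=\frac13\int\big(\vartheta(\xi)+\vartheta(\eta)+\vartheta(\zeta)\big)^2d\omega\ge0 .
\end{equation}
If $Hf=0$, then $i\vartheta=2\widehat{Wf}/G$ is continuous. By \eqref{square}, $\vartheta$ is additive, hence linear, and so $f\in Z$. Conversely, $\|\partial_jW\|_Y\le\|\partial_j(W^2)\|_{L^2}<\infty$ and $H\partial_jW=0$.
\end{proof}

Next we need a negative direction among the even functions. For $j=1,2,3$, put
\[
I_j(f,g):=\int\frac{\xi_j}{\xi_1}\hat f\,\overline{\hat g}\,d\xi .
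\]
These are bounded symmetric forms on $Y$, and $I_1$ is the $L^2$ product.

\begin{lemma}\label{lem:neg}
There is an even $e\in Y$ with $\ip{He}e<0$ and $I_j(W,e)=0$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
Let $j\in\{2,3\}$. The shear $W(z_1+tz_j,z_\perp)$ preserves $\int W^3$, and its squared norm is $\|W\|_Y^2+4tI_j(W,W)+2t^2\|W\|_{L^2}^2$. Since $W$ is a maximizer, $I_j(W,W)=0$.

The function $W_t(z):=tW(t^{1/2}z_1,tz_\perp)$ solves $(m(D)+t-1)W_t=W_t^2$ and depends continuously on $t$ in $Y$. The quotient $d_t:=(W_t-W)/(t-1)$ converges as a distribution when $t\to1$, and
\[
(m(D)-W-W_t)d_t=-W_t .
\]
If $\|d_t\|_Y\to\infty$ along a sequence, then $d_t/\|d_t\|_Y\rightharpoonup0$ in $Y$, and testing the equation with $d_t/\|d_t\|_Y^2$ gives $1=o(1)$. So $d_t$ is bounded, and it converges weakly to an even $v\in Y$ with $Hv=-W$.

We have $\|W_t\|_{L^2}^2=t^{-1/2}\|W\|_{L^2}^2$, and $I_j(W_t,W_t)=0$ for $j=2,3$. Differentiation at $t=1$ gives $I_1(W,v)=-\frac14\|W\|_{L^2}^2$ and $I_2(W,v)=I_3(W,v)=0$. Hence $e:=W+4v$ satisfies the three constraints, and
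\[
\ip{He}e=\ip{HW}e=-\|W\|_Y^2-4\|W\|_{L^2}^2<0 .\qedhere
\]
\end{proof}

We can now run a minimization like the one in Section 3 of \cite{AIK}. The even kernel of $H$, which is unknown, plays no part.

\begin{proposition}\label{prop:KP}
There are $\nu>0$ and $f\in Y\setminus\{0\}$ such that
\begin{equation}\label{KPeig}
\big(m(\xi)-i\nu/\xi_1\big)\hat f=2\widehat{Wf}\quad\mbox{a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Let $\cD_0$ be the Hilbert space of even $e\in Y$ with $\partial_1^{-1}e\in Y^*$, and put
\[
\cD:=\{e\in\cD_0:\ \ip{\partial_1^{-1}e}{\partial_jW}=0,\ j=1,2,3\}.
\]
Here $\ip{\partial_1^{-1}e}{\partial_jW}=-I_j(W,e)$. Since $\cD_0$ is dense in the even part of $Y$ and the three constraints are continuous on $Y$, Lemma \ref{lem:neg} shows that $\ip{He}e<0$ for some $e\in\cD$.

By Lemma \ref{lem:odd} and the Fredholm property, $H$ is coercive on the odd functions that are $Y$-orthogonal to $Z$. Let $H_-^{-1}$ denote its inverse, defined on the odd elements of $Y^*$ that annihilate $Z$. On $\cD$, the form
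\[
\Theta(e):=\ip{\partial_1^{-1}e}{H_-^{-1}\partial_1^{-1}e}
\]
is comparable to $\|\partial_1^{-1}e\|_{Y^*}^2$. If $\|e_n\|_Y=1$ and $\Theta(e_n)\to0$, then $e_n\rightharpoonup0$ in $Y$, and so $\int We_n^2\to0$. It follows that
\begin{equation}\label{garding}
\ip{He}e\ge\tfrac12\|e\|_Y^2-C\,\Theta(e)\qquad(e\in\cD).
\end{equation}
We can therefore define $\nu\in(0,\infty)$ by
\[
-\nu^2:=\inf\{\ip{He}e:\ e\in\cD,\ \Theta(e)=1\}.
\]
By \eqref{garding}, a minimizing sequence is bounded in $\cD_0$. A weak limit $e\in\cD$ satisfies $\Theta(e)\le1$ and $-\nu^2\Theta(e)\le\ip{He}e\le-\nu^2$. Hence $\Theta(e)=1$, and $e$ is a minimizer.

By the Lagrange multiplier rule, there is $\zeta\in Z$ such that
\[
\ip{He}{\tilde e}+\nu^2\ip{\partial_1^{-1}\tilde e}{H_-^{-1}\partial_1^{-1}e}=\ip{\partial_1^{-1}\tilde e}{\zeta}
\qquad\mbox{for all }\tilde e\in\cD_0 .
\]
Put $o:=\zeta/\nu-\nu H_-^{-1}\partial_1^{-1}e$. Then $Ho+\nu\partial_1^{-1}e=0$ and $He+\nu\partial_1^{-1}o=0$, as identities between Fourier transforms on $\{\xi_1\ne0\}$. So $f:=e+o$ satisfies \eqref{KPeig}.
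\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $c_n\to\sqrt2$ and $U_n\in\cG_{c_n}$. Pass to the subsequence of Lemma \ref{lem:CM}, take $\nu$ from Proposition \ref{prop:KP}, and put $\mu_0:=\nu/(2\sqrt2)$. We shall show that, for large $n$, $U_n$ has an unstable eigenvalue $\lambda_n$ with $\lambda_n/\e_n^3\to\mu_0$. Since the sequence is arbitrary, this and Lemma \ref{lem:N}(ii) imply the theorem. We drop the index $n$.

\smallskip\noindent\emph{Step 1: the coefficients.}
Write $U=\sqrt\rho\,e^{i\varphi}$, with $\rho=1+\e^2N(z)$ and $\varphi=\e\theta(z)$. By Lemma \ref{lem:CM} and the embedding $W^{1,6}\subset C^{1/2}$,
\begin{equation}\label{unif}
N\to-W/3,\qquad\partial_1\theta\to-\sqrt2\,W/6\qquad\mbox{uniformly},
\end{equation}
and the oscillation of $|U|$ on unit balls in $x$ is $O(\e^{5/2})$. By elliptic regularity, every $x$-derivative of $U$, and hence of $|U|$, is bounded uniformly in $n$. Interpolation with the derivatives of order $20$ shows that $\nabla_x|U|$ and $\nabla_x^2|U|$ are $O(\e^{9/4})$. The real part of $F_c(U)/U=0$ then gives
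\[
|\nabla_x\varphi|^2=\e^2(c\,\partial_1\theta-N)+\Delta_x|U|/|U|=o(\e^2).
\]
With $\nabla_\e:=(\partial_{z_1},\e\nabla_{z_\perp})=\e^{-1}\nabla_x$, we conclude that
\begin{equation}\label{small}
\|\nabla_\e\rho\|_{L^\infty}+\e^2\|\nabla_{z_\perp}\theta\|_{L^\infty}\to0 .
\end{equation}

\smallskip\noindent\emph{Step 2: the rescaled eigenvalue problem.}
By \eqref{TW}, the field $J:=\rho(2\nabla\varphi-ce_1)$ is divergence free. For $y=U(a+ib)$, the equation $-iL_Uy=\lambda y$ becomes
\begin{equation}\label{hydro}
\begin{split}
-{\rm div}(\rho\nabla a)+2\rho^2a+J\cdot\nabla b+\lambda\rho b&=0,\\
-{\rm div}(\rho\nabla b)-{\rm div}(aJ)-\lambda\rho a&=0 .
\end{split}
\end{equation}
Complexification means that $a$, $b$ and $\lambda$ may be complex. It suffices to find a nonzero solution in $\mathcal H:=H^1\times\dot H^1$. Indeed, for $\lambda\ne0$ the first equation gives $b\in H^{-1}$, hence $b\in H^1$, and then $a,b\in H^2$ by elliptic regularity.

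Put $\rho a=\e^2\alpha(z)$, $b=\e\beta(z)$, $\lambda=\e^3\mu$ and $h=(\alpha,\beta)$. Since $2-c^2=\e^2$, the weak form of \eqref{hydro} is
\begin{equation}\label{weak}
\mathcal B(h,\tilde h)+\mu\int(\beta\tilde\alpha-\alpha\tilde\beta)\,dz=0\qquad\mbox{for all }\tilde h\in C_c^\infty .
\end{equation}
Here $\mathcal B$ is the symmetric bilinear form given, for real $h$, by
\begin{align*}
\mathcal B(h,h)&=\|h\|_\e^2+\int\rho|\nabla_\e(\alpha/\rho)|^2-|\nabla_\e\alpha|^2+N|\nabla_\e\beta|^2+4\alpha\nabla_\e\theta\cdot\nabla_\e\beta,\\
\|h\|_\e^2&:=\int|\nabla_\e\alpha|^2+|\alpha|^2+\e^{-2}|\partial_1\beta-c\alpha|^2+|\nabla_\perp\beta|^2 .
\end{align*}
We equip $\mathcal H$ with the norm $\|\cdot\|_\e$, and $\mathcal H^*$ with the dual norm. The map $\Pi h:=\alpha$ has norm at most $1$ from $\mathcal H$ to $L^2$, and $\|\partial_1\beta-\sqrt2\alpha\|_{L^2}\le C\e\|h\|_\e$. By \eqref{unif}, $2N+4\sqrt2\,\partial_1\theta\to-2W$ uniformly. Together with \eqref{small}, this shows that
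\[
\mathcal B(h,h)=\|h\|_\e^2-2\int W\alpha^2+\ip{D_\e h}h,\qquad\|D_\e\|_{\mathcal H\to\mathcal H^*}\to0,
\]
with $D_\e$ symmetric. So \eqref{weak} reads
\begin{equation}\label{op}
M_\e(D,\mu)h+D_\e h=2\Pi^*(W\Pi h),
\end{equation}
where, with $s:=\xi_1^2+\e^2|\xi_\perp|^2$,
\[
M_\e(\xi,\mu):=\begin{pmatrix}s+2\e^{-2}&\mu-ic\e^{-2}\xi_1\\-\mu+ic\e^{-2}\xi_1&\e^{-2}s\end{pmatrix}.
\]

\smallskip\noindent\emph{Step 3: the free resolvent.}
For $\xi\ne0$, the matrix $M:=M_\e(\xi,0)$ is Hermitian and positive, and it is the symbol of $\|\cdot\|_\e^2$. We have $M^{-1/2}M_\e(\xi,\mu)M^{-1/2}=1+\mu S$ with $S$ skew-Hermitian. For $\Re\mu>0$ and real $t$, $|1+i\mu t|\ge\Re\mu/|\mu|$. Hence $R_\e(\mu):=M_\e(D,\mu)^{-1}$ is an analytic family of operators $\mathcal H^*\to\mathcal H$, of norm at most $|\mu|/\Re\mu$. The operator $\Pi R_\e(\mu)\Pi^*$ has the symbol
\[
r_\e(\xi,\mu)=\frac{s}{s^2+\xi_1^2+2|\xi_\perp|^2-2ic\mu\xi_1+\e^2\mu^2},
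\]
and the same matrix bound gives
\[
|r_\e(\xi,\mu)|\le\frac{|\mu|}{\Re\mu}\,r_\e(\xi,0)\le\frac{|\mu|}{\Re\mu}\min\Big\{1,\frac1{2|\xi|}\Big\}.
\]
By dominated convergence,
\begin{equation}\label{L4}
r_\e(\cdot,\mu)\to r_0(\cdot,\mu):=\big(m-2\sqrt2\,i\mu/\xi_1\big)^{-1}\quad\mbox{in }L^4(\R^3),
\end{equation}
locally uniformly in $\Re\mu>0$. Likewise, $\|r_0(\cdot,\mu)\|_{L^4}\to0$ as $\mu\to+\infty$.

The H\"older and Hausdorff--Young inequalities give
\begin{equation}\label{HY}
\|r(D)(Wf)\|_{L^2}\le C\|r\|_{L^4}\|W\|_{L^4}\|f\|_{L^2}.
\end{equation}
The operator $r(D)W$ is Hilbert--Schmidt for $r\in L^2$, and therefore compact for $r\in L^4$. Thus $\cK_0(\mu):=2r_0(D,\mu)W$ is an analytic family of compact operators on $L^2$. The operator $1-\cK_0(\mu)$ is invertible for large real $\mu$, and it is not invertible at $\mu_0$ by \eqref{KPeig}. By the analytic Fredholm theorem, it is invertible on the boundary of every sufficiently small closed disc $O$ centered at $\mu_0$.

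\smallskip\noindent\emph{Step 4: persistence of the eigenvalue.}
Fix such a disc. For large $n$ and $\mu\in O$, put
\[
\tilde R_\e(\mu):=(1+R_\e(\mu)D_\e)^{-1}R_\e(\mu),\qquad\cK_\e(\mu):=2\Pi\tilde R_\e(\mu)\Pi^*W .
\]
Since $\|D_\e\|\to0$, \eqref{L4} and \eqref{HY} show that $\cK_\e\to\cK_0$ in norm, uniformly on $O$. Hence $1-\cK_\e$ is Fredholm of index zero on $O$, and its inverse is uniformly bounded on $\partial O$.

Suppose that it were invertible on all of $O$ along a subsequence. By the maximum principle, its inverse would be uniformly bounded at $\mu_0$, and then $1-\cK_0(\mu_0)$ would be injective, which is false. So for all large $n$ there are $\mu\in O$ and $f\neq0$ with $f=\cK_\e(\mu)f$. The function $h:=2\tilde R_\e(\mu)\Pi^*(Wf)$ satisfies $\Pi h=f$ and \eqref{op}. Thus $\e^3\mu$ is an unstable eigenvalue. Since $O$ is arbitrarily small, the claim follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
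\section{Proof of Theorem \ref{thm:slope}}\label{sec:slope}

We now pass from the instability to the sign of the slope.

\begin{proof}[Proof of Theorem \ref{thm:slope}]
(i) Theorem \ref{thm:lin} and Lemma \ref{lem:N} give $p'>0$ on $(c_*,\sqrt2)\setminus\Sigma$. Let $c\in\Sigma$, $c>c_*$, and let $U\in\cG_c$. The limits $p(c\pm0)$ exist by monotonicity, and they are finite by Lemma \ref{lem:T}(iii). Since $T$ is continuous, its one-sided derivatives at $c$ are $-p(c\pm0)$. So \eqref{support} gives
\[
p(c-0)\le P(U)\le p(c+0).
\]
As $\Sigma$ is locally finite, it follows that $P(U_1)<P(U_2)$, and that $p\le P(U_2)$ on $(c_1,c_2)\setminus\Sigma$. Since $E=T+cP$ on $\cG_c$,
\[
E(U_2)-E(U_1)=c_2P(U_2)-c_1P(U_1)-\int_{c_1}^{c_2}p\,dc\ge c_1\big(P(U_2)-P(U_1)\big)>0 .
\]

(ii) By Lemmas \ref{lem:T}(iv) and \ref{lem:CM}, the continuous function $T(c)/(\sqrt2-c)$ tends to $\infty$ at both ends of $(0,\sqrt2)$. Let $p_0$ be its minimum, and let $c_0$ be the largest point where it is attained. The function
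\[
g(c):=T(c)-p_0(\sqrt2-c)
\]
is nonnegative, vanishes at $c_0$, and is positive for $c>c_0$. Together with \eqref{support}, this implies $g(c)=O((c-c_0)^2)$.

By Theorem \ref{thm:curve}, on some interval $(c_0,c_0+\delta)$ disjoint from $\Sigma$, the function $g''=-p'$ is either positive throughout or nonpositive throughout. In the second case $g\le0$ there, which is false. Hence $p'<0$ and $g'=p_0-p>0$ on this interval. For $U\in\cG_c$ with $c\in(c_0,c_0+\delta)$, we obtain
\[
E(U)-\sqrt2P(U)=T(c)-(\sqrt2-c)p(c)>g(c)>0 .
\]
The infimum of $E$ at fixed momentum $P>0$ is at most $\sqrt2P$ (Theorem 1.1 of \cite{CM2}), so $U$ is not a minimizer. The stability of $\cG_c$ follows from Theorem \ref{thm:crit}(i).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AIK} T. Akahori, S. Ibrahim and H. Kikuchi, Linear instability and nondegeneracy of ground state for combined power-type nonlinear scalar field equations with the Sobolev critical exponent and large frequency parameter, arXiv preprint (2018).
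\bibitem{Al} J. P. Albert, Positivity properties and stability of solitary-wave solutions of model equations for long waves, Comm. Partial Differential Equations 17 (1992).
\bibitem{BR} N. G. Berloff and P. H. Roberts, Motions in a Bose condensate X, J. Phys. A 37 (2004).
\bibitem{BGS} F. B\'ethuel, P. Gravejat and J.-C. Saut, Travelling waves for the Gross--Pitaevskii equation II, Comm. Math. Phys. 285 (2009).
\bibitem{BT} B. Buffoni and J. F. Toland, Analytic Theory of Global Bifurcation, Princeton University Press, 2003.
\bibitem{BLSS} L. Bugiera, E. Lenzmann, A. Schikorra and J. Sok, On symmetry of traveling solitary waves for dispersion generalized NLS, Nonlinearity 33 (2020).
\bibitem{CM1} D. Chiron and M. Mari\c s, Rarefaction pulses for the nonlinear Schr\"odinger equation in the transonic limit, Comm. Math. Phys. 326 (2014); arXiv:1210.1315.
\bibitem{CM2} D. Chiron and M. Mari\c s, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, Arch. Ration. Mech. Anal. 226 (2017); arXiv:1203.1912.
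\bibitem{dBS} A. de Bouard and J.-C. Saut, Solitary waves of generalized Kadomtsev--Petviashvili equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).
\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).
\bibitem{Ge1} P. G\'erard, The Cauchy problem for the Gross--Pitaevskii equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).
\bibitem{Ge2} P. G\'erard, The Gross--Pitaevskii equation in the energy space, Contemp. Math. 473 (2008).
\bibitem{GR} J. M. Gon\c calves Ribeiro, Instability of symmetric stationary states for some nonlinear Schr\"odinger equations with an external magnetic field, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 54 (1991).
\bibitem{Gr} P. Gravejat, Decay for travelling waves in the Gross--Pitaevskii equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).
\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).
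\bibitem{GLQW} C. Gui, S. Lai, G. Qin and J. Wei, Planar Gross--Pitaevskii traveling waves at every subsonic speed, arXiv:2609.08906.
\bibitem{JLZ} J. Jin, Z. Lin and C. Zeng, Invariant manifolds of traveling waves of the 3D Gross--Pitaevskii equation in the energy space, Comm. Math. Phys. 364 (2018); arXiv:1711.07619.
\bibitem{JPR} C. A. Jones, S. J. Putterman and P. H. Roberts, Motions in a Bose condensate V, J. Phys. A 19 (1986).
\bibitem{JR} C. A. Jones and P. H. Roberts, Motions in a Bose condensate IV, J. Phys. A 15 (1982).
\bibitem{LWZ} Z. Lin, Z. Wang and C. Zeng, Stability of traveling waves of nonlinear Schr\"odinger equation with nonzero condition at infinity, Arch. Ration. Mech. Anal. 222 (2016); arXiv:1405.2583.
\bibitem{Liu} Y. Liu, Strong instability of solitary-wave solutions to a Kadomtsev--Petviashvili equation in three dimensions, J. Differential Equations 180 (2002).
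\bibitem{Ma} M. Mari\c s, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, Ann. of Math. 178 (2013); arXiv:0903.0354.
\bibitem{Sh} J. Shatah, Stable standing waves of nonlinear Klein--Gordon equations, Comm. Math. Phys. 91 (1983).
\end{thebibliography}

\end{document}
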